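\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\ddt}{\frac{\d}{\d t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\Test}{{\rm Test}}
\newcommand{\Ent}{{\rm Ent}}
\renewcommand{\div}{{\rm div}}

\title{Second order differentiation formula on $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

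\maketitle

\begin{abstract}
We show that the second order differentiation formula along $W_2$-geodesics, obtained by Gigli and Tamanini in finite dimension, holds on every $\RCD(K,\infty)$ space. It holds for all functions in $W^{2,2}$, rather than $H^{2,2}$, and without any assumption on the supports. In finite dimension we prove it along every test plan concentrated on geodesics, optimal or not. The proof applies the heat flow separately to the curve of measures and to the potentials, and controls the errors by a duality gap.
\end{abstract}

\tableofcontents

\section{Main result and comments}

This paper concerns the link between the Hessian, defined through integration by parts in \cite{Gigli18}, and second derivatives along geodesics. The setting is an $\RCD(K,\infty)$ space $(\X,\sfd,\mm)$ with $K\in\R$ (see \cite{AGS14b}, \cite{AGMR15}). As usual, $(\X,\sfd)$ is complete and separable, and $\mm$ has full support and is finite on bounded sets. Local compactness is not assumed.

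Let $\e_t(\gamma):=\gamma_t$ and $\ell(\gamma):=\sfd(\gamma_0,\gamma_1)$ for $\gamma\in C([0,1],\X)$. By {\bf geodesic test plan} we mean a probability measure $\ppi$ on $C([0,1],\X)$, concentrated on constant speed minimizing geodesics, such that $\ell\in L^2(\ppi)$ and $(\e_t)_*\ppi\leq C_\ppi\mm$ for some constant $C_\ppi$ and all $t\in[0,1]$. It is {\bf optimal} if
\[
\int\ell^2\,\d\ppi=W_2^2\big((\e_0)_*\ppi,(\e_1)_*\ppi\big).
\]
By \cite[Theorem 2.3.18]{Gigli18}, for a.e.\ $t$ a geodesic test plan has a velocity $\ppi'_t$ in the pullback module $\e_t^*L^2(T\X)$. It satisfies $|\ppi'_t|=\ell$ and
\begin{equation}\label{eq:speed}
f\circ\e_t-f\circ\e_0=\int_0^t\la\nabla f,\ppi'_r\ra\,\d r\quad\text{in }L^1(\ppi),\qquad\forall f\in W^{1,2}(\X),\ t\in[0,1].
\end{equation}
Here and below, vector fields and tensors are tacitly pulled back by $\e_t$ when they are paired with $\ppi'_t$.

Suppose that $\ppi$ is optimal and has bounded support. Let $\phi_t$ be such that $-(s-t)\phi_t$ is a Kantorovich potential from $(\e_t)_*\ppi$ to $(\e_s)_*\ppi$ for some $s\neq t$. The first order differentiation formula (\cite{Gigli13}, \cite[Theorem 1]{GT18}) states that for $h\in W^{1,2}(\X)$ the curve $t\mapsto h\circ\e_t\in L^2(\ppi)$ is $C^1$ and
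\begin{equation}\label{eq:first}
\ddt(h\circ\e_t)=\la\nabla h,\nabla\phi_t\ra\circ\e_t\qquad\forall t\in[0,1].
\end{equation}
This needs no bound on the dimension. Its second order counterpart was proved by Gigli and Tamanini under such a bound:

\begin{Theorem}[\cite{GT18}, \cite{GT21}]\label{thm:GT}
Assume that $\X$ is $\RCD(K,N)$ with $N<\infty$, that $\ppi$ is an optimal geodesic test plan with bounded support, and that $h\in H^{2,2}(\X)$. Then $t\mapsto h\circ\e_t$ belongs to $C^2([0,1],L^2(\ppi))$ and
\begin{equation}\label{eq:GT}
\frac{\d^2}{\d t^2}(h\circ\e_t)=\Hess(h)(\nabla\phi_t,\nabla\phi_t)\circ\e_t\qquad\forall t\in[0,1].
\end{equation}
\end{Theorem}

Our main result removes the restriction $N<\infty$ and weakens the other hypotheses too. To allow for unbounded speeds we use the weighted measure
\[
\bar\ppi:=(1+\ell^2)^{-2}\,\ppi .
\]

\begin{Theorem}\label{thm:main}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space and $\ppi$ a geodesic test plan. Assume at least one of the following:
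\begin{itemize}
\item[\rm(A)] $\ppi$ is optimal;
\item[\rm(B)] $\X$ is $\RCD(K,N)$ for some $N<\infty$.
\end{itemize}
Then the velocity has a representative $\ppi'_t$, defined for every $t\in[0,1]$ and satisfying $|\ppi'_t|\leq\ell$, with the following property. For every $h\in W^{2,2}(\X)$ the curve $t\mapsto h\circ\e_t$ belongs to $C^2([0,1],L^2(\bar\ppi))$ and
\begin{equation}\label{eq:main}
\ddt(h\circ\e_t)=\la\nabla h,\ppi'_t\ra,\qquad\frac{\d^2}{\d t^2}(h\circ\e_t)=\Hess(h)(\ppi'_t,\ppi'_t)\qquad\forall t\in[0,1].
\end{equation}
\end{Theorem}

If $\ell$ is bounded, then $L^2(\bar\ppi)=L^2(\ppi)$ with equivalent norms. If $\ppi$ is optimal with bounded support, a comparison of \eqref{eq:first} with \eqref{eq:main} gives $\ppi'_t=\e_t^*\nabla\phi_t$ for every $t$. Hence \emph{Theorem \ref{thm:GT} holds for $N=\infty$ and for all $h\in W^{2,2}(\X)$}.

What we shall prove is the following version for vector fields.

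\begin{Theorem}\label{thm:vector}
Under the assumptions of Theorem \ref{thm:main}, and with the same representative $\ppi'_t$, for every $X\in W^{1,2}_C(T\X)$ the curve $t\mapsto\la X,\ppi'_t\ra$ belongs to $C^1([0,1],L^2(\bar\ppi))$ and
\begin{equation}\label{eq:vector}
\ddt\la X,\ppi'_t\ra=\nabla X(\ppi'_t,\ppi'_t)\qquad\forall t\in[0,1].
\end{equation}
\end{Theorem}

Theorem \ref{thm:main} follows by taking $X=\nabla h$ and using \eqref{eq:speed}.

There is also a formulation in terms of measures. On an $\RCD(K,\infty)$ space, two probability measures with bounded densities and bounded supports are joined by a unique $W_2$-geodesic, and this is induced by an optimal geodesic test plan (\cite{Rajala12}, \cite{RS14}). Integrating \eqref{eq:main} with respect to this plan we obtain:

\begin{Theorem}\label{thm:measures}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space and $(\mu_t)$ a $W_2$-geodesic whose endpoints have bounded densities and bounded supports. For every $h\in W^{2,2}(\X)$ the function $t\mapsto\int h\,\d\mu_t$ is in $C^2([0,1])$ and, with $\phi_t$ as in \eqref{eq:first},
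\[
\frac{\d^2}{\d t^2}\int h\,\d\mu_t=\int\Hess(h)(\nabla\phi_t,\nabla\phi_t)\,\d\mu_t\qquad\forall t\in[0,1].
\]
\end{Theorem}

Some remarks on the hypotheses are in order.
\begin{itemize}
\item[-] \emph{Dimension.} The proof of Theorem \ref{thm:GT} approximates geodesics by entropic interpolations, whose estimates depend on the Li--Yau inequality and hence on $N$. We use neither of these tools.

\item[-] \emph{Optimality.} Case (B) cannot be reduced to case (A) by cutting the plan into pieces. For example, let $J$ be the rotation of $\R^2$ by a right angle, and let $\ppi$ be the law of $t\mapsto x+tJx$ with $x$ uniform in the unit disc. The map $(I+tJ)(I+rJ)^{-1}$ from time $r$ to time $t\neq r$ is not symmetric. So no restriction of $\ppi$ to a set of positive measure is optimal, on any time interval.

\item[-] \emph{Function spaces.} The spaces $H^{2,2}$ and $H^{1,2}_C$ used in \cite{GT18} are the closures of the test objects in $W^{2,2}$ and $W^{1,2}_C$, and they can be strictly smaller. On $\X=[0,1]$, functions in $H^{2,2}$ satisfy the Neumann condition, so $h(x)=x^2$ lies in $W^{2,2}\setminus H^{2,2}$.

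\item[-] \emph{Supports.} As pointed out in \cite{GT18}, without bounded supports one cannot expect the right hand side of \eqref{eq:GT} to be $\ppi$-integrable. The weight in $\bar\ppi$ takes care of this. If $\ell\in L^4(\ppi)$, then $L^2(\bar\ppi)$ embeds continuously in $L^1(\ppi)$, so \eqref{eq:main} can still be integrated with respect to $\ppi$.

\item[-] We do not know whether the formula holds when (A) and (B) both fail. These assumptions enter the argument only through Proposition \ref{pro:gap}.
\end{itemize}

A related line of work deduces convexity from one-sided bounds on the Hessian by changing the reference measure: see \cite{Ketterer15}, \cite{Han18}, \cite{GKKO20}, which include results for $N=\infty$, and the discussion in \cite{BG23}. Recently it was shown in \cite{OpenAI26} that, for $N<\infty$, a bounded continuous upper bound on the distributional Hessian of a bounded Lipschitz function passes to every single geodesic. That theorem is not contained in ours. On the other hand, these results are inequalities and do not identify the second derivative. To our knowledge, the identity was previously available only in the form of Theorem \ref{thm:GT} and its consequences, such as those used in \cite{Deng25}.

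Theorem \ref{thm:main} also gives inequalities of this kind. By Fubini's theorem, $h\circ\gamma\in W^{2,2}(0,1)$ for $\ppi$-a.e.\ $\gamma$. If $\Hess(h)\geq k$ $\mm$-a.e.\ for some Borel function $k$, then $(h\circ\gamma)''\geq\ell(\gamma)^2\,k\circ\gamma$ for $\ppi$-a.e.\ $\gamma$. No boundedness or continuity of $h$ or $k$ is required.

\section{Proof of the main result}

\subsection{The choice of the approximation procedure}

We begin with an informal description. Suppose that densities $\sigma_t$ solve $\partial_t\sigma_t+\div(v_t\sigma_t)=0$, and let $(f_t)$ be a family of functions. If everything is smooth, then
\begin{equation}\label{eq:formal}
\ddt\int\la X,\nabla f\ra\sigma\,\d\mm=\int\Big(\nabla X(v,\nabla f)+\Hess(f)(X,v-\nabla f)+\big\la X,\nabla\big(\partial_tf+\tfrac12|\nabla f|^2\big)\big\ra\Big)\sigma\,\d\mm .
\end{equation}
Along a geodesic the last two terms formally vanish. For $v=\nabla f$ this is the computation, coming from \cite{Gigli18}, on which \cite{GT21} is based. Entropic interpolation is a regularization that preserves the relation $v=\nabla f$.

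We give up this relation. We run the heat flow for time $s$ on the potentials and for time $\eps-s$ on the curve of measures. Up to errors of order $\eps$, the regularized potentials are Hamilton--Jacobi subsolutions and are optimal in the dual transport problem. This makes both $|v-\nabla f|^2$ and $\partial_tf+\frac12|\nabla f|^2$ of order $\eps$ in the mean. After averaging in $s\in(0,\eps)$, the Bochner inequality gives enough control on derivatives to discard the last two terms of \eqref{eq:formal}.

Several ingredients come from earlier work. The interplay between the heat flow and Hamilton--Jacobi subsolutions underlies Kuwada's duality \cite{Kuwada10} and the commutation property in \cite{BGL15}. Splitting the time as $s+(\eps-s)$ is the classical interpolation of Bakry--\'Emery theory. Colding and Naber \cite{CN12} obtained integral Hessian bounds for heat regularized distance functions along the interior of a geodesic from an excess estimate, and Deng \cite{Deng25} extended them to $\RCD(K,N)$ spaces. The Hessian bound in \eqref{eq:second} below is an analogue of theirs.

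\subsection{Calculus tools}

Put $\kappa:=\max\{-K,0\}$. Norms of tensors are Hilbert--Schmidt norms. We use the language of \cite{Gigli18} and the following known facts.

\medskip
\noindent\underline{Heat flow} (\cite{AGS14b}, \cite{AGMR15}, \cite{Savare14}). The heat flow $P_s$ is a symmetric, mass preserving Markov semigroup, strongly continuous on $L^1$, $L^2$ and $W^{1,2}$. It acts on measures too, with $P_sf(x)=\int f\,\d P_s\delta_x$. The space
\[
\Test(\X):=\{f\in D(\Delta)\cap L^\infty:\ |\nabla f|\in L^\infty,\ \Delta f\in W^{1,2}\}
\]
is dense in the separable space $W^{1,2}(\X)$. For $f\in L^2\cap L^\infty$ and $s>0$ we have
\begin{equation}\label{eq:reg}
P_sf\in\Test(\X),\qquad\|\nabla P_sf\|_{L^\infty}\leq C(K,s)\|f\|_{L^\infty}.
\end{equation}

If $\mu,\nu\in\mathscr P_2(\X)$ have finite entropy, the evolution variational inequality
\[
\frac{\d}{\d s}\frac12W_2^2(P_s\mu,\nu)+\frac K2W_2^2(P_s\mu,\nu)\leq\Ent_\mm(\nu)-\Ent_\mm(P_s\mu)
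\]
holds for a.e.\ $s>0$. The curve $(P_s\mu)_{s\in[0,1]}$ is $W_2$-bounded, and the entropy is bounded from below on $W_2$-bounded sets. Integrating, we get
\begin{equation}\label{eq:evi}
W_2^2(P_\eps\mu,\nu)\leq W_2^2(\mu,\nu)+C(\mu,\nu)\,\eps\qquad\forall\eps\in(0,1).
\end{equation}
On an $\RCD(K,N)$ space with $N<\infty$, the two-time contraction estimate \cite[Theorem 3]{EKS15}, with one of the times sent to $0$, gives the same bound for Dirac masses:
\begin{equation}\label{eq:eks}
\int\sfd^2(\cdot,z)\,\d P_\eps\delta_x\leq\sfd^2(x,z)+C(K,N,D)\,\eps\qquad\text{if }\sfd(x,z)\leq D,\ \eps\in(0,1).
\end{equation}

\medskip
\noindent\underline{Bochner inequality} (\cite{Savare14}, \cite[Theorem 3.3.8 and Proposition 3.3.22]{Gigli18}). If $f\in\Test(\X)$, then $f\in W^{2,2}(\X)$, $|\nabla f|^2\in W^{1,2}(\X)$ and $\frac12\d|\nabla f|^2=\Hess(f)(\nabla f,\cdot)$. For every non-negative $\zeta\in W^{1,2}\cap L^\infty$,
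\begin{equation}\label{eq:bochner}
-\int\Big(\tfrac12\la\nabla\zeta,\nabla|\nabla f|^2\ra+\zeta\la\nabla f,\nabla\Delta f\ra\Big)\d\mm\geq\int\zeta\big(|\Hess(f)|^2-\kappa|\nabla f|^2\big)\d\mm .
\end{equation}

\medskip
\noindent\underline{Covariant derivative} (\cite[Sections 3.2--3.4]{Gigli18}). A field $X\in L^2(T\X)$ is in $W^{1,2}_C(T\X)$ if there is a tensor $\nabla X\in L^2(T^{\otimes2}\X)$ such that
\begin{equation}\label{eq:ibp}
-\int\la X,\nabla f\ra\,\div U\,\d\mm=\int\big(\nabla X(U,\nabla f)+\Hess(f)(X,U)\big)\d\mm
\end{equation}
whenever $U=k\nabla g$ and $f,g,k\in\Test(\X)$.

If $h\in W^{2,2}(\X)$, then $\nabla h\in W^{1,2}_C(T\X)$ and $\nabla\nabla h=\Hess(h)$. Indeed, the definition of $W^{2,2}$ is the part of \eqref{eq:ibp} that is symmetric in $f,g$, written for $X=\nabla h$. The antisymmetric part involves only $\nabla h$ and holds for $h\in\Test(\X)$, hence for all $h\in W^{1,2}(\X)$.

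Test vector fields are finite sums of fields $k\nabla g$ as above. They belong to $W^{1,2}_C(T\X)$ and are dense in $L^2(T\X)$, and their tensor products span a dense subspace of $L^2(T^{\otimes2}\X)$. A test vector field $U$ satisfies $|U|^2\in W^{1,2}(\X)$ and $|\nabla|U|^2|\leq2|U||\nabla U|$.

\medskip
\noindent\underline{Heat flow of vector fields} (\cite[Sections 3.5--3.6]{Gigli18}, \cite{Braun22}). Let $H^{1,2}_H(T\X)$ be the closure of the test vector fields in the Hodge norm. Convergence $U_n\to U$ in this space implies $L^2$ convergence of $U_n$, $\div U_n$ and $\nabla U_n$ (\cite[Corollary 3.6.4]{Gigli18}). The Hodge Laplacian generates a self-adjoint semigroup $\vec P_s$ on $L^2(T\X)$, which for $s>0$ maps $L^2(T\X)$ continuously into $H^{1,2}_H(T\X)$. For $f\in W^{1,2}(\X)$ and $Z\in L^2(T\X)$,
\begin{equation}\label{eq:hsu}
\vec P_s\nabla f=\nabla P_sf,\qquad|\vec P_sZ|\leq e^{\kappa s}P_s|Z| .
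\end{equation}
The last bound is the Hess--Schrader--Uhlenbrock inequality, proved on $\RCD(K,\infty)$ spaces in \cite[Theorem A]{Braun22}.

\medskip
We shall need \eqref{eq:ibp} for a larger class of fields $U$.

\begin{Lemma}\label{le:ibp}
Identity \eqref{eq:ibp} holds for all $X\in W^{1,2}_C(T\X)$, $f\in\Test(\X)$ and $U\in H^{1,2}_H(T\X)$ with $|U|\in L^\infty$.
\end{Lemma}

\begin{proof}
We have $\la X,\nabla f\ra\in L^2$, $|\nabla X||\nabla f|\in L^2$ and $|\Hess(f)||X|\in L^1$. So \eqref{eq:ibp} passes to the limit along any sequence of fields which is bounded in $L^\infty$ and converges in $L^2$ together with the divergences. Approximating $k$ by $P_{1/n}k$, we deduce that it holds for finite sums of fields $k\nabla g$ with $k\in W^{1,2}\cap L^\infty$ and $g\in\Test(\X)$.

Now let $U_n$ be test vector fields converging to $U$ in $H^{1,2}_H(T\X)$. Put
\[
c:=\|U\|_{L^\infty}+1,\qquad S_n:=\{|U_n|>c\},\qquad\chi_n:=\min\{1,c/|U_n|\}.
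\]
By the chain rule applied to $|U_n|^2$ we have $1-\chi_n\in W^{1,2}\cap L^\infty$ and $|U_n||\nabla\chi_n|\leq{\bf 1}_{S_n}|\nabla U_n|$. Thus \eqref{eq:ibp} holds for $\chi_nU_n$. Moreover $|\chi_nU_n|\leq c$ and
\[
|\chi_nU_n-U_n|+|\div(\chi_nU_n)-\div U_n|\leq{\bf 1}_{S_n}\big(|U_n|+|\div U_n|+|\nabla U_n|\big).
\]
The sum in brackets converges in $L^2$, and $\mm(S_n)\leq\|U_n-U\|_{L^2}^2\to0$. Hence the right hand side tends to $0$ in $L^2$, and we can pass to the limit.
\end{proof}

\subsection{Heat regularization: definition}

From now until the end of the proof of Proposition \ref{pro:weak}, $\ppi$ is a geodesic test plan \emph{with bounded support}, and (A) or (B) holds. We put $\mu_t:=(\e_t)_*\ppi$ and $E:=\int\ell^2\,\d\ppi$, and we fix $0<a<b<1$. Constants denoted by $C$ may depend on the space and on $\ppi,a,b$, but not on $\eps$.

An {\bf $L$-subsolution} is a Lipschitz function $\varphi:[a,b]\times\X\to\R$ with bounded support such that, for a.e.\ $t$,
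\[
\tfrac12|\nabla\varphi_t|^2\leq-\partial_t\varphi_t\leq\tfrac12L^2\qquad\mm\text{-a.e.}
\]
In particular $t\mapsto\varphi_t$ is Lipschitz with values in $L^2$ and in $L^\infty$. The next statement provides subsolutions whose duality gap, after running the heat flow for time $\eps$, is at most of order $\eps$.

\begin{Proposition}\label{pro:gap}
There are constants $L\geq\|\ell\|_{L^\infty(\ppi)}$ and $C$ with the following property. For every $\eps\in(0,1)$ there are a finite Borel partition $(\Gamma_j)$ of $C([0,1],\X)$ and $L$-subsolutions $\varphi^j$ such that
\begin{equation}\label{eq:gap}
\sum_j\int_{\Gamma_j}\big(P_\eps\varphi^j_b(\gamma_b)-P_\eps\varphi^j_a(\gamma_a)\big)\,\d\ppi(\gamma)\geq\frac{b-a}2E-C\eps .
\end{equation}
\end{Proposition}

\begin{proof}
Let $B\subset\X$ be a closed bounded set containing the curves in the support of $\ppi$, and let $D$ be its diameter. Since $L$ can always be increased, we may ignore the requirement $L\geq\|\ell\|_{L^\infty(\ppi)}$.

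\smallskip
\noindent\emph{Case} (A). We use the trivial partition and a subsolution independent of $\eps$. By Kantorovich duality on $B$ (\cite[Theorem 5.10]{Villani09}) there are bounded continuous functions $g_0,g_1$ on $B$ with
\[
g_1(y)-g_0(x)\leq\tfrac12\sfd^2(x,y),\qquad\int g_1\,\d\mu_1-\int g_0\,\d\mu_0=\frac E2 .
\]
Adding a constant to both, we assume $g_0\geq0$. Define on $\X$
\[
\varphi_0(x):=\sup_{y\in B}\big(g_1(y)-\tfrac12\sfd^2(x,y)\big)^+,\qquad\varphi_t(x):=\inf_{y\in\X}\Big(\varphi_0(y)+\frac{\sfd^2(x,y)}{2t}\Big).
\]
The function $\varphi_0$ is Lipschitz with bounded support, and $0\leq\varphi_t\leq\varphi_0$. We use the standard properties of the Hopf--Lax formula on a length space (\cite[Section 3]{AGS14a}): $\varphi$ is Lipschitz, it satisfies $\frac12|\nabla\varphi_t|^2\leq-\partial_t\varphi_t\leq\frac12{\rm Lip}(\varphi_0)^2$ a.e., and
\begin{equation}\label{eq:hl}
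\varphi_t(y)-\varphi_r(x)\leq\frac{\sfd^2(x,y)}{2(t-r)}\qquad\text{for }0\leq r<t\leq1 .
\end{equation}
So $\varphi$ is an $L$-subsolution with $L={\rm Lip}(\varphi_0)$. On $B$ we have $\varphi_0\leq g_0$ and $\varphi_1\geq g_1$, whence $\int\varphi_1\,\d\mu_1-\int\varphi_0\,\d\mu_0\geq E/2$.

The measures $\mu_t$ have finite entropy, and $W_2^2(\mu_r,\mu_t)\leq(t-r)^2E$. Thus \eqref{eq:hl} and \eqref{eq:evi} give
\begin{align*}
\int P_\eps\varphi_a\,\d\mu_a-\int\varphi_0\,\d\mu_0&\leq\frac{W_2^2(P_\eps\mu_a,\mu_0)}{2a}\leq\frac a2E+C\eps,\\
\int\varphi_1\,\d\mu_1-\int P_\eps\varphi_b\,\d\mu_b&\leq\frac{W_2^2(P_\eps\mu_b,\mu_1)}{2(1-b)}\leq\frac{1-b}2E+C\eps .
\end{align*}
Adding these inequalities we get \eqref{eq:gap}.

\smallskip
\noindent\emph{Case} (B). Now $B$ is compact. So there are a finite Borel partition $(\Gamma_j)$ and points $x_j\in B$ such that $\sfd(\gamma_0,x_j)\leq\eps$ for $\ppi$-a.e.\ $\gamma\in\Gamma_j$. Put $c:=D^2/(2a)$ and
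\[
\varphi^j_t:=\min\Big\{\frac{\sfd^2(x_j,\cdot)}{2t},\,c\Big\}-c .
\]
This is an $L$-subsolution with $L=D/a$. For $\ppi$-a.e.\ $\gamma\in\Gamma_j$, estimate \eqref{eq:eks} gives
\[
P_\eps\varphi^j_a(\gamma_a)+c\leq\frac{\sfd^2(x_j,\gamma_a)}{2a}+C\eps\leq\frac a2\ell(\gamma)^2+C\eps .
\]
The triangle inequality and the bound $c\geq D^2/2$ imply that
\[
\varphi^j_b+c\geq\frac{\sfd^2(x_j,\gamma_1)}2-\frac{\sfd^2(\cdot,\gamma_1)}{2(1-b)}\qquad\text{on }\X .
\]
Integrating with respect to $P_\eps\delta_{\gamma_b}$ and using \eqref{eq:eks} again, we find
\[
P_\eps\varphi^j_b(\gamma_b)+c\geq\frac12\ell(\gamma)^2-\frac{1-b}2\ell(\gamma)^2-C\eps=\frac b2\ell(\gamma)^2-C\eps .
\]
Subtracting the bound at time $a$ and integrating in $\gamma$ yields \eqref{eq:gap}.
\end{proof}

Inequality \eqref{eq:gap} is unaffected if we refine the partition and keep the same subsolution on all the pieces of a cell. Fix a countable algebra $\mathscr A=\{A_1,A_2,\dots\}$ generating the Borel sets of $C([0,1],\X)$. We can then assume that
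\begin{equation}\label{eq:refine}
A_n\text{ is a union of cells }\Gamma_j\text{ whenever }n\leq1/\eps .
\end{equation}

Let $\ppi_j$ be the restriction of $\ppi$ to $\Gamma_j$, not normalized. Its density $\rho^j_t$ and, for a.e.\ $t$, its momentum $Z^j_t\in L^2(T\X)$ are defined by
\[
\rho^j_t\mm:=(\e_t)_*\ppi_j,\qquad\int\la Y,Z^j_t\ra\,\d\mm=\int\la Y,\ppi'_t\ra\,\d\ppi_j\quad\forall Y\in L^2(T\X).
\]
Let $\lambda^j_t\circ\e_t$ be the conditional expectation of $\ell$ given $\e_t$ under $\ppi_j$. Since $|\ppi'_t|=\ell$, we have
\begin{equation}\label{eq:Z}
|Z^j_t|\leq\lambda^j_t\rho^j_t,\qquad0\leq\lambda^j_t\leq L,\qquad\sum_j\int(\lambda^j_t)^2\rho^j_t\,\d\mm\leq E .
\end{equation}

Put $\Lambda:=e^\kappa L$. For every $j$, every $s\in(0,\eps]$ and a.e.\ $t\in[a,b]$, the {\bf heat regularization} consists of
\begin{equation}\label{eq:def}
\begin{gathered}
\sigma:=P_{\eps-s}\rho^j_t,\qquad v:=\frac{\vec P_{\eps-s}Z^j_t}{\sigma},\qquad f:=P_s\varphi^j_t,\\
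u:=-\partial_tf-\tfrac12|\nabla f|^2+\kappa\Lambda^2s+\eps ,
\end{gathered}
\end{equation}
where $\partial_tf=P_s\partial_t\varphi^j_t$. The dependence on $\eps,j,s,t$ is omitted from the notation. By \eqref{eq:hsu} and \eqref{eq:Z}, the numerator of $v$ vanishes a.e.\ on $\{\sigma=0\}$, and we put $v:=0$ there.

For $s<\eps$ the field $v\sigma$ is bounded in $H^{1,2}_H(T\X)$ uniformly in $t$. Apply \eqref{eq:speed} to $P_{\eps-s}g$ with $g\in W^{1,2}(\X)$, integrate with respect to $\ppi_j$ and use \eqref{eq:hsu}. This shows that, for $s<\eps$, the curve $t\mapsto\sigma\in L^2$ is Lipschitz and
\begin{equation}\label{eq:ce}
\partial_t\sigma+\div(v\sigma)=0\qquad\text{in }L^2,\text{ for a.e.\ }t .
\end{equation}

Finally, we collect all the variables $(j,s,t,x)$ in a single measure $\nn_\eps$:
\[
\int F\,\d\nn_\eps:=\sum_j\frac1\eps\int_0^\eps\!\!\int_a^b\!\!\int F\sigma\,\d\mm\,\d t\,\d s .
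\]
Its total mass is $b-a\leq1$.

\subsection{Heat regularization: uniform control and convergence}

\begin{Proposition}\label{pro:bounds}
Let $M:=\frac12L^2+\kappa\Lambda^2+1$. The following bounds hold for all $\eps\in(0,1)$.
\begin{itemize}
\item[-] \underline{Zeroth order.} For every Borel function $g\geq0$ on $\X$,
\begin{equation}\label{eq:zero}
\int g\,\d\nn_\eps\leq C_\ppi\int g\,\d\mm .
\end{equation}
\item[-] \underline{First order.} We have $|v|\leq\Lambda$, $|\nabla f|\leq\Lambda$ and $\eps\leq u\leq M$. Moreover
\begin{gather}
\int|v|^2\,\d\nn_\eps\leq e^{2\kappa\eps}(b-a)E,\label{eq:energy}\\
\int\big(u+|v-\nabla f|^2\big)\d\nn_\eps\leq C\eps .\label{eq:defect}
\end{gather}
\item[-] \underline{Second order.}
\begin{equation}\label{eq:second}
\int\Big(|\Hess(f)|^2+\frac{|\nabla u|^2}{\sqrt u}\Big)\d\nn_\eps\leq C .
\end{equation}
\end{itemize}
\end{Proposition}

\begin{proof}
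\emph{Zeroth order.} It suffices to note that $\sum_j\sigma=P_{\eps-s}\big(\sum_j\rho^j_t\big)\leq C_\ppi$.

\smallskip
\noindent\emph{First order.} By \eqref{eq:hsu} and \eqref{eq:Z} we have $|v|\sigma\leq e^{\kappa\eps}P_{\eps-s}(\lambda^j_t\rho^j_t)$. Hence $|v|\leq\Lambda$. The Cauchy--Schwarz inequality for $P_{\eps-s}$ gives $|v|^2\sigma\leq e^{2\kappa\eps}P_{\eps-s}((\lambda^j_t)^2\rho^j_t)$, so that
\begin{equation}\label{eq:energy2}
\sum_j\int|v|^2\sigma\,\d\mm\leq e^{2\kappa\eps}E\qquad\text{for every }s\in(0,\eps]\text{ and a.e.\ }t .
\end{equation}
This proves \eqref{eq:energy}.

Again by \eqref{eq:hsu}, $|\nabla f|^2\leq e^{2\kappa s}P_s(|\nabla\varphi^j_t|^2)\leq\Lambda^2$. Since $\varphi^j$ is an $L$-subsolution,
\[
\tfrac12L^2\geq-\partial_tf\geq\tfrac12P_s(|\nabla\varphi^j_t|^2)\geq\tfrac12e^{-2\kappa s}|\nabla f|^2\geq\tfrac12|\nabla f|^2-\kappa\Lambda^2s .
\]
Thus $\eps\leq u\leq M$.

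The function $t\mapsto\int P_\eps\varphi^j_t\,\rho^j_t\,\d\mm=\int f\sigma\,\d\mm$ does not depend on $s$. Choosing $s<\eps$ and using \eqref{eq:ce}, we see that it is Lipschitz on $[a,b]$, with derivative
\[
\int\big(\partial_tf+\la\nabla f,v\ra\big)\sigma\,\d\mm=\int\Big(\tfrac12|v|^2-\tfrac12|v-\nabla f|^2-u+\kappa\Lambda^2s+\eps\Big)\sigma\,\d\mm .
\]
By the symmetry of the two semigroups, the left hand side is the same for all $s\in(0,\eps]$. So this expression for the derivative is valid for $s=\eps$ as well. Integrate in $t$, sum over $j$, and use \eqref{eq:gap} and \eqref{eq:energy2}. For every $s\in(0,\eps]$ we obtain
\begin{equation}\label{eq:defect2}
\sum_j\int_a^b\!\!\int\Big(u+\tfrac12|v-\nabla f|^2\Big)\sigma\,\d\mm\,\d t\leq(e^{2\kappa\eps}-1)\frac{b-a}2E+C\eps\leq C\eps .
\end{equation}
Averaging in $s$ gives \eqref{eq:defect}.

\smallskip
\noindent\emph{Second order.} Fix $j$ and a time $t$ at which the objects in \eqref{eq:def} are defined and the subsolution inequalities hold. We let $s$ vary. Put $q:=-\partial_t\varphi^j_t\in L^2\cap L^\infty$ and $c_s:=\kappa\Lambda^2s+\eps$, so that
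\[
u-c_s=P_sq-\tfrac12|\nabla f|^2\in W^{1,2}(\X).
\]
The curve $s\mapsto f\in W^{1,2}(\X)$ is smooth for $s>0$, and $|\nabla f|\leq\Lambda$. Hence $s\mapsto u-c_s\in L^2$ is locally Lipschitz on $(0,\eps]$, and
\[
\partial_su=\Delta P_sq-\la\nabla f,\nabla\Delta f\ra+\kappa\Lambda^2 .
\]
By \eqref{eq:bochner}, for every non-negative $\zeta\in W^{1,2}\cap L^1\cap L^\infty$ we then have
\begin{equation}\label{eq:super}
\int\big(\zeta\,\partial_su+\la\nabla\zeta,\nabla u\ra\big)\d\mm\geq\int\zeta\,|\Hess(f)|^2\,\d\mm .
\end{equation}

Let $\beta(z):=(1+2\sqrt M)z-\frac43z^{3/2}$. On $[\eps,M]$ this function is smooth and satisfies
\[
0\leq\beta(z)\leq(1+2\sqrt M)z,\qquad\beta'(z)\geq1,\qquad\beta''(z)=-z^{-1/2}.
\]
Consider
\[
\Phi(s):=\int\beta(u)\sigma\,\d\mm=\int\big(\beta(u)-\beta(c_s)\big)\sigma\,\d\mm+\beta(c_s)\,\ppi(\Gamma_j).
\]
The two factors in the last integral belong to $W^{1,2}(\X)$. As $L^2$-valued functions of $s$, they are continuous on $(0,\eps]$ and locally Lipschitz on $(0,\eps)$. So $\Phi$ has the same regularity. Use $\partial_s\sigma=-\Delta\sigma$ and choose $\zeta:=\beta'(u)\sigma$, which is admissible in \eqref{eq:super} and satisfies $\zeta\geq\sigma$. For a.e.\ $s$ we get
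\begin{align*}
\Phi'(s)&=\int\beta'(u)\big(\sigma\,\partial_su+\la\nabla u,\nabla\sigma\ra\big)\d\mm\\
&=\int\big(\zeta\,\partial_su+\la\nabla\zeta,\nabla u\ra-\beta''(u)|\nabla u|^2\sigma\big)\d\mm
\geq\int\Big(|\Hess(f)|^2+\frac{|\nabla u|^2}{\sqrt u}\Big)\sigma\,\d\mm .
\end{align*}
Since $\Phi\geq0$, it follows that
\[
\int_0^\eps\!\!\int\Big(|\Hess(f)|^2+\frac{|\nabla u|^2}{\sqrt u}\Big)\sigma\,\d\mm\,\d s\leq\Phi(\eps)\leq(1+2\sqrt M)\int u\sigma\,\d\mm\,\Big|_{s=\eps}.
\]
Integrate in $t$, sum over $j$ and divide by $\eps$. Estimate \eqref{eq:defect2} with $s=\eps$ gives \eqref{eq:second}.
\end{proof}

Next we show that both $v$ and $\nabla f$ converge to the velocity of the plan.

\begin{Proposition}\label{pro:conv}
For all $\eta\in C([a,b])$, $X\in L^2(T\X)$ and $A\in L^2(T^{\otimes2}\X)$,
\begin{align*}
\lim_{\eps\downarrow0}\int\eta(t)\la X,\nabla f\ra\,\d\nn_\eps&=\int_a^b\eta(t)\int\la X,\ppi'_t\ra\,\d\ppi\,\d t,\\
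\lim_{\eps\downarrow0}\int\eta(t)A(v,\nabla f)\,\d\nn_\eps&=\int_a^b\eta(t)\int A(\ppi'_t,\ppi'_t)\,\d\ppi\,\d t .
\end{align*}
\end{Proposition}

\begin{proof}
Let $\hat\ppi$ be the product of $\ppi$ with the Lebesgue measure on $[a,b]$, and fix $\theta>0$.

\smallskip
\noindent\emph{Step 1: approximation of the velocity.} Let $(g_n)$ be a dense sequence in $W^{1,2}(\X)$ with $g_1=0$. The functions
\[
|\ppi'_t-\e_t^*\nabla g_n|^2=\ell^2-2\la\nabla g_n,\ppi'_t\ra+|\nabla g_n|^2\circ\e_t
\]
define elements of $L^1(\hat\ppi)$. Their infimum over $n$ vanishes $\hat\ppi$-a.e., because pullbacks of gradients generate $\e_t^*L^2(T\X)$. By dominated convergence there are $k\in\mathbb N$ and a measurable index $i=i(\gamma,t)\in\{1,\dots,k\}$ such that $Y:=\nabla g_i$ satisfies
\begin{equation}\label{eq:Y}
\int|\ppi'_t-Y|^2\,\d\hat\ppi<\theta^2 .
\end{equation}
This strict inequality survives a modification of $i$ on a set of small measure. So we may assume that the level sets of $i$ are finite unions of products of a set in $\mathscr A$ and an interval. By \eqref{eq:refine}, for small $\eps$ the index $i(\gamma,t)$ depends only on $t$ and on the cell $\Gamma_j$ containing $\gamma$. Thus $Y$ also makes sense in integrals with respect to $\nn_\eps$.

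\smallskip
\noindent\emph{Step 2: comparison with $v$ and $\nabla f$.} Let $G_1,\dots,G_k\in L^1(\mm)+L^2(\mm)$. The strong continuity of the heat flow and the bound $\mu_t\leq C_\ppi\mm$ give
\begin{equation}\label{eq:scalar}
\int\eta\,G_i\,\d\nn_\eps=\frac1\eps\int_0^\eps\!\!\int\eta(t)\,(P_{\eps-s}G_i)(\gamma_t)\,\d\hat\ppi\,\d s\ \longrightarrow\ \int\eta(t)\,G_i(\gamma_t)\,\d\hat\ppi .
\end{equation}
In particular $\int|Y|^2\,\d\nn_\eps\to\int|Y|^2\,\d\hat\ppi$. In the same way, by the definition of $v$ and \eqref{eq:hsu},
\[
\int\la Y,v\ra\,\d\nn_\eps=\frac1\eps\int_0^\eps\!\!\int\la\nabla P_{\eps-s}g_i,\ppi'_t\ra\,\d\hat\ppi\,\d s\ \longrightarrow\ \int\la Y,\ppi'_t\ra\,\d\hat\ppi .
\]
Also, \eqref{eq:energy} gives $\limsup_{\eps\downarrow0}\int|v|^2\,\d\nn_\eps\leq\int|\ppi'_t|^2\,\d\hat\ppi$. Expanding the square and using \eqref{eq:Y}, and then \eqref{eq:defect}, we obtain
\begin{equation}\label{eq:close}
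\limsup_{\eps\downarrow0}\|v-Y\|_{L^2(\nn_\eps)}\leq\theta,\qquad\limsup_{\eps\downarrow0}\|\nabla f-Y\|_{L^2(\nn_\eps)}\leq\theta .
\end{equation}

\smallskip
\noindent\emph{Step 3: conclusion.} Let $\bar Y:=\min\{1,\Lambda/|Y|\}\,Y$. The projection onto the ball of radius $\Lambda$ is $1$-Lipschitz and fixes $v$, $\nabla f$ and $\ppi'_t$. Hence \eqref{eq:Y} and \eqref{eq:close} hold with $\bar Y$ in place of $Y$. We have
\begin{align*}
|A(v,\nabla f)-A(\bar Y,\bar Y)|&\leq\Lambda|A|\big(|v-\bar Y|+|\nabla f-\bar Y|\big),\\
|A(\ppi'_t,\ppi'_t)-A(\bar Y,\bar Y)|&\leq2\Lambda|A|\,|\ppi'_t-\bar Y| .
\end{align*}
The norms of $|A|$ in $L^2(\nn_\eps)$ and in $L^2(\hat\ppi)$ are at most $\sqrt{C_\ppi}\|A\|_{L^2}$. Applying \eqref{eq:scalar} to $G_i=A(\bar Y,\bar Y)$, we conclude that
\[
\limsup_{\eps\downarrow0}\Big|\int\eta\,A(v,\nabla f)\,\d\nn_\eps-\int\eta\,A(\ppi'_t,\ppi'_t)\,\d\hat\ppi\Big|\leq4\Lambda\sqrt{C_\ppi}\,\|\eta\|_\infty\|A\|_{L^2}\,\theta .
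\]
As $\theta$ is arbitrary, the second claim follows. The first follows in the same way from $|\la X,\nabla f-\bar Y\ra|\leq|X||\nabla f-\bar Y|$ and \eqref{eq:scalar} with $G_i=\la X,\bar Y\ra$.
\end{proof}

\subsection{Passage to the limit}

We first obtain an integrated form of \eqref{eq:vector}.

\begin{Proposition}\label{pro:weak}
Let $\ppi$ be a geodesic test plan with bounded support, and assume {\rm(A)} or {\rm(B)}. For every $X\in W^{1,2}_C(T\X)$ and $\eta\in C^1_c(0,1)$,
\begin{equation}\label{eq:weak}
-\int_0^1\eta'(t)\int\la X,\ppi'_t\ra\,\d\ppi\,\d t=\int_0^1\eta(t)\int\nabla X(\ppi'_t,\ppi'_t)\,\d\ppi\,\d t .
\end{equation}
\end{Proposition}

\begin{proof}
Choose $0<a<b<1$ such that $\eta$ is supported in $(a,b)$. Fix $\eps$, $j$ and $s\in(0,\eps)$. By \eqref{eq:reg}, the curve $t\mapsto\nabla f$ is Lipschitz for the $L^\infty$ norm. It is also Lipschitz in $L^2(T\X)$, with derivative $\nabla\partial_tf$. Hence $t\mapsto\la X,\nabla f\ra\in L^2$ is Lipschitz, and for a.e.\ $t$ its derivative is
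\[
\la X,\nabla\partial_tf\ra=-\la X,\nabla u\ra-\Hess(f)(X,\nabla f).
\]
The field $U:=v\sigma$ is bounded and belongs to $H^{1,2}_H(T\X)$. By \eqref{eq:ce} and Lemma \ref{le:ibp}, the function $t\mapsto\int\la X,\nabla f\ra\sigma\,\d\mm$ is Lipschitz, and for a.e.\ $t$
\[
\ddt\int\la X,\nabla f\ra\sigma\,\d\mm=\int\big(\nabla X(v,\nabla f)+R\big)\sigma\,\d\mm,\qquad R:=\Hess(f)(X,v-\nabla f)-\la X,\nabla u\ra .
\]
Multiply by $\eta$, integrate in $t$, average in $s$ and sum over $j$. This gives
\begin{equation}\label{eq:approx}
-\int\eta'\la X,\nabla f\ra\,\d\nn_\eps=\int\eta\,\nabla X(v,\nabla f)\,\d\nn_\eps+\int\eta R\,\d\nn_\eps .
\end{equation}

Put $F:=|v-\nabla f|^2+\sqrt u$. By Proposition \ref{pro:bounds} we have $F\leq C$ and $\int F\,\d\nn_\eps\leq C\sqrt\eps$. The Cauchy--Schwarz inequality, \eqref{eq:second} and \eqref{eq:zero} show that, for every $k>0$,
\begin{align*}
\Big(\int|R|\,\d\nn_\eps\Big)^2&\leq\int\Big(|\Hess(f)|^2+\frac{|\nabla u|^2}{\sqrt u}\Big)\d\nn_\eps\int|X|^2F\,\d\nn_\eps\\
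&\leq Ck^2\sqrt\eps+C\int_{\{|X|>k\}}|X|^2\,\d\mm .
\end{align*}
Letting first $\eps\downarrow0$ and then $k\to\infty$, we see that the last term of \eqref{eq:approx} tends to $0$. By Proposition \ref{pro:conv}, the other two terms converge to those of \eqref{eq:weak}.
\end{proof}

It remains to localize in $\gamma$, which we do by restricting the plan as in \cite{GT18}, and to prove continuity in time.

\begin{proof}[Proof of Theorem \ref{thm:vector}]
Let $\ppi$ be as in the statement, with possibly unbounded support. At every time at which $\ppi'_t$ is defined and $|\ppi'_t|\leq\ell$, we have
\begin{equation}\label{eq:norms}
\|\la X,\ppi'_t\ra\|_{L^2(\bar\ppi)}\leq\sqrt{C_\ppi}\,\|X\|_{L^2},\qquad\|A(\ppi'_t,\ppi'_t)\|_{L^2(\bar\ppi)}\leq\sqrt{C_\ppi}\,\|A\|_{L^2}
\end{equation}
for all $X\in L^2(T\X)$ and $A\in L^2(T^{\otimes2}\X)$.

\smallskip
\noindent\emph{Step 1: localization.} Let $\Gamma\subset C([0,1],\X)$ be a bounded Borel set with $\ppi(\Gamma)>0$. The normalized restriction of $\ppi$ to $\Gamma$ is a geodesic test plan with bounded support, and its velocity is the restriction of $\ppi'_t$. It is optimal if $\ppi$ is (\cite[Theorem 4.6]{Villani09}). So \eqref{eq:weak} holds with the inner integrals restricted to $\Gamma$. Since $\Gamma$ is arbitrary, for each $X\in W^{1,2}_C(T\X)$ and $\eta\in C^1_c(0,1)$ we get
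\[
-\int_0^1\eta'(t)\la X,\ppi'_t\ra\,\d t=\int_0^1\eta(t)\,\nabla X(\ppi'_t,\ppi'_t)\,\d t\qquad\text{in }L^2(\bar\ppi).
\]
In view of \eqref{eq:norms}, $t\mapsto\la X,\ppi'_t\ra$ therefore agrees a.e.\ with a Lipschitz curve $[0,1]\ni t\mapsto T_t(X)\in L^2(\bar\ppi)$, and
\begin{equation}\label{eq:T}
T_t(X)-T_0(X)=\int_0^t\nabla X(\ppi'_r,\ppi'_r)\,\d r .
\end{equation}

\smallskip
\noindent\emph{Step 2: the velocity at every time.} The map $T_t$ is linear. For fixed $X$, the bound
\[
|T_t(X)|\leq\ell\,|X|\circ\e_t\qquad\ppi\text{-a.e.}
\]
holds for a.e.\ $t$. It then holds for every $t$, because $t\mapsto g\circ\e_t\in L^2(\ppi)$ is continuous for each $g\in L^2(\mm)$, as one sees by approximating $g$ with bounded continuous functions.

Fix $t\in[0,1]$. For a finite Borel partition $(S_n)$ of $C([0,1],\X)$ and fields $X_n\in W^{1,2}_C(T\X)$, consider the assignment
\[
\sum_n{\bf 1}_{S_n}\e_t^*X_n\ \longmapsto\ \sum_n{\bf 1}_{S_n}T_t(X_n).
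\]
By the bound above, it is a well defined linear map on a dense subspace of $\e_t^*L^2(T\X)$, and it is pointwise bounded by $\ell\,|\cdot|$. Since $\ell\in L^2(\ppi)$, the Riesz theorem for Hilbert modules represents it by a unique element of $\e_t^*L^2(T\X)$, whose pointwise norm is at most $\ell$. By separability this element equals $\ppi'_t$ for a.e.\ $t$. We take it as the definition of $\ppi'_t$ for every $t$. Then $T_t(X)=\la X,\ppi'_t\ra$, and \eqref{eq:norms} holds, for all $t\in[0,1]$.

\smallskip
\noindent\emph{Step 3: continuity of the derivative.} Let $A=X_1\otimes X_2$, where $X_1,X_2$ are test vector fields. Then $A(\ppi'_t,\ppi'_t)=T_t(X_1)T_t(X_2)$ is continuous in $t$ with respect to convergence in measure, and it is dominated by a multiple of $\ell^2\in L^2(\bar\ppi)$. Hence it is continuous in $L^2(\bar\ppi)$. Such tensors span a dense subspace of $L^2(T^{\otimes2}\X)$. By \eqref{eq:norms}, the curve $t\mapsto A(\ppi'_t,\ppi'_t)\in L^2(\bar\ppi)$ is thus continuous for every $A\in L^2(T^{\otimes2}\X)$.

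In particular the integrand in \eqref{eq:T} is continuous. So $t\mapsto\la X,\ppi'_t\ra$ belongs to $C^1([0,1],L^2(\bar\ppi))$, and \eqref{eq:vector} holds for every $t\in[0,1]$.
\end{proof}

\end{document}
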